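\documentclass[12pt, oneside]{article}
\usepackage[english]{babel}
\usepackage{natbib}
\setcitestyle{authoryear,open={(},close={)}}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\gt}{\mathfrak{t}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}

\begin{document}

\title{The Surface Tension Exponent of the Ising Model\\ in Four and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the rate at which the surface tension of the nearest-neighbor Ising model on $\Z^d$ vanishes at the critical point. For every $d\geq 5$ it lies between two constant multiples of $(\beta-\beta_c)^{3/2}$, and for $d=4$ it equals $(\beta-\beta_c)^{3/2+o(1)}$. This is the exponent predicted by the van der Waals theory of interfaces. The classical inequalities place the exponent only in the interval $[1,2]$.

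The lower bound comes from comparing the sparse quadratic form of the lattice with a Curie-Weiss quadratic form on blocks of the size of the correlation length. The second form depends only on block magnetizations, so it is easy to estimate across an interface. The difficulty is that forcing an interface amounts to conditioning on an exponentially unlikely event, so the comparison cannot afford additive errors. We obtain a purely multiplicative one from a reversed Simon--Lieb inequality that is uniform over subgraphs. The upper bound comes from weakening the couplings in a sequence of nested slabs. No lace expansion or small parameter is used.
\end{abstract}

\section{Introduction}

The critical exponents of the Ising model above four dimensions have been studied for a long time. They are of two kinds: those that describe a homogeneous phase, and those that describe the boundary between two phases. Much is known about the first kind. \cite{A82} and \cite{AG83} found the exponent of the susceptibility, and \cite{AF86} found those of the magnetization. \cite{DP25} obtained sharp lower bounds on the two-point function and the exponent of the high-temperature correlation length. More recently, \cite{LPS24} treated finite-size effects on the torus, \cite{DMPS26} gave a random walk approach to mean field behavior, and \cite{P26} studied the mass of the near-critical model.

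The basic exponent of the second kind is the number $\mu$ for which the surface tension satisfies $\tau(\beta)\approx(\beta-\beta_c)^\mu$ as $\beta\downarrow\beta_c$. The exact solution of \cite{O44} gives $\mu=1$ for $d=2$. The van der Waals theory predicts $\mu=3/2$ \citep{CH58,RW82}, and this value is expected for all $d\geq4$. \cite{ABCP96} justified that theory for Kac potentials, with the interaction range sent to infinity at a fixed temperature. For the nearest-neighbor model, the closest results are the two inequalities
\begin{equation}\label{eq:classical}
\tau(\beta)\leq 2\beta\, m^*(\beta)^2,\qquad \frac{d\tau}{d\beta}\geq 2m^*(\beta)^2
\end{equation}
of \cite{BLP80} and \cite{LP81}, where $m^*$ is the spontaneous magnetization. For $d\geq5$ they give $c(\beta-\beta_c)^2\leq\tau(\beta)\leq C(\beta-\beta_c)$. To our knowledge neither power has been improved. Each misses the prediction by one factor of the correlation length.

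Our approach is related to an idea from hypothesis testing. \cite{BN18} observed that on a Hamming sphere the quadratic form of a sparse regular graph stays close to a Curie-Weiss form, which is a function of the magnetization alone. A small sparse interaction can therefore be traded for a mean field one. We make a similar trade, but our setting differs in two ways: 1) the reference measure is at low temperature and is not permutation invariant; and 2) the comparison has to hold in the presence of an interface.

We first prove an abstract result, Theorem~\ref{thm:abstract}, which compares a uniform external field with an arbitrary weaker one. In high dimensions it has the following meaning.

\begin{theorem}[Informal version of Corollary~\ref{cor:cw}]
Let $d\geq5$, and cut the lattice into blocks of side $c(\beta-\beta_c)^{-1/2}$. When a small positive field is replaced by any field of no larger absolute value, the nearest-neighbor form $\sum_{x\sim y}\sigma_x\sigma_y$ loses, in expectation, at least a constant multiple of what the Curie-Weiss forms of the blocks lose.
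\end{theorem}

Taking a field that changes sign across a hyperplane gives the lower bound in our main result.

\begin{theorem}[Informal version of Theorems~\ref{thm:high} and~\ref{thm:four}]
For $d\geq5$ the surface tension is of order $(\beta-\beta_c)^{3/2}$ in every direction. For $d=4$ it is $(\beta-\beta_c)^{3/2+o(1)}$.
\end{theorem}

\begin{remark}
The correlation length exponent is $\nu=1/2$ for $d\geq4$. Hence the hyperscaling relation $\mu=(d-1)\nu$ of \cite{W65} holds for $d=4$ and fails for every $d\geq5$. We do not prove that $\tau(\beta)/(\beta-\beta_c)^{3/2}$ converges, and we do not identify the logarithmic correction for $d=4$.
\end{remark}

The upper bound, Theorem~\ref{thm:upper}, is valid in every dimension. If the exponents exist, it reads $\mu\geq2\hat\beta+1-\nu$, where $\hat\beta$ is the exponent of $m^*$ and $\nu$ is that of the sharp length defined below. The first inequality in \eqref{eq:classical} gives $\mu\geq2\hat\beta$.

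\paragraph{Outline.} The next subsection relates the surface tension to Hamming spheres. Section~\ref{sec:notation} fixes notation, lists the published results we use and explains the idea of the proof. Section~\ref{sec:abstract} states the abstract comparison, and Section~\ref{sec:high} applies it for $d\geq5$. Section~\ref{sec:reverse} contains the estimates behind the comparison, and Section~\ref{sec:upper} the upper bound. Section~\ref{sec:four} treats $d=4$. The longer proofs are in the appendices.

\subsection{Motivating example: the cost of prescribing the magnetization}

Consider a box of side $L$ with plus boundary conditions, at $\beta>\beta_c$. Suppose that we restrict the configuration to the Hamming spheres on which the magnetization per site is at most $(1-2v)m^*$, for a small $v>0$. The system responds by forming a droplet of the minus phase of volume $vL^d$. By the Wulff construction \citep{B99,CP00,B05,B06}, the restriction has probability $\exp(-(W+o(1))L^{d-1})$, where $W$ is the integral of the surface tension over the boundary of the optimal droplet. Theorem~\ref{thm:high} shows that for $d\geq5$ the rate $W$ is of order $(\beta-\beta_c)^{3/2}v^{(d-1)/d}$. This example is not used in the proofs.

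\section{Notation and Definitions}\label{sec:notation}

We write $|x|$ for the supremum norm, $x\sim y$ for nearest neighbors in $\Z^d$, and $\sigma_e=\sigma_x\sigma_y$ for an edge $e=xy$. The positive constants $c,C$ depend only on $d$ unless stated otherwise, and $a\asymp b$ means $cb\leq a\leq Cb$.

\subsection{Ising Model}

For a finite graph $K$ with couplings $J_e\geq0$, let $\la\cdot\ra_K$ be the expectation under the measure proportional to $\exp(\sum_eJ_e\sigma_e)$ on $\{-1,1\}^{V(K)}$. If $E$ is a set of edges, $K\setminus E$ is obtained by setting their couplings to zero. If $S$ is a set of vertices, $K\setminus S$ is obtained by doing this for all edges that meet $S$. By the Griffiths inequalities, each $\la\prod_{x\in A}\sigma_x\ra_K$ is nonnegative and increasing in the couplings.

On $\Z^d$ with coupling $\beta$ and field $h>0$ the Gibbs state is unique \citep{LM72}. We denote it by $\la\cdot\ra_{\beta,h}$. Its magnetization $m(\beta,h)$ decreases to $m^*(\beta)$ as $h\downarrow0$. For $\beta<\beta_c$ let $G_\beta(x)=\la\sigma_0\sigma_x\ra_{\beta,0}$ and $\chi(\beta)=\sum_xG_\beta(x)$. The \emph{sharp length} $R(\beta)$ is the least $k\geq1$ for which some set $S\ni0$ of diameter at most $2k$ satisfies
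\begin{equation}\label{eq:sharp}
\beta\sum_{a\in S,\ a'\notin S,\ a\sim a'}\la\sigma_0\sigma_a\ra_S<\tfrac12,
\end{equation}
where $\la\cdot\ra_S$ has coupling $\beta$ on the edges inside $S$. We use the following results, for $d\geq4$ and $0<\eps\leq\beta_c/2$.

\begin{enumerate}
\item[\textbf{F1}] \citep{FSS76} Let $\beta\geq\beta_c/2$. The Fourier transform of $\la\sigma_0\sigma_x\ra_{\beta,h}-m(\beta,h)^2$ for $h>0$, and that of $G_\beta$ for $\beta<\beta_c$, lie between $0$ and $C|k|^{-2}$. Also $G_\beta(x)\leq C|x|^{2-d}$ for $x\neq 0$; see \cite{DP25}.
\item[\textbf{F2}] \citep{A82,AG83} $\chi(\beta_c-\eps)\asymp\eps^{-1}$ for $d\geq5$, and $\chi(\beta_c-\eps)=\eps^{-1+o(1)}$ for $d=4$.
\item[\textbf{F3}] \citep{AF86,ABF87} $m^*(\beta_c+\eps)\asymp\eps^{1/2}$ for $d\geq5$, and $m^*(\beta_c+\eps)=\eps^{1/2+o(1)}$ for $d=4$.
\item[\textbf{F4}] \citep{DP25} $R(\beta_c-\eps)\asymp\eps^{-1/2}$ for $d\geq5$, and $R(\beta_c-\eps)=\eps^{-1/2+o(1)}$ for $d=4$. For $\beta=\beta_c-\eps$ and $2\leq|x|\leq R(\beta)$, we have $G_\beta(x)\geq c|x|^{2-d}$ if $d\geq5$, and $G_\beta(x)\geq c|x|^{-2}/\log|x|$ if $d=4$.
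\end{enumerate}

\subsection{Surface Tension}\label{sec:tension}

Let $\Lambda\subset\Z^d$ be finite, with nonnegative couplings on its nearest-neighbor edges, which we call \emph{lattice edges}. Let $p$ and $f$ be external fields on $\Lambda$ with $|f|\leq p$. We mark the quantities for the field $p$ by a superscript $+$, and those for $f$ by a superscript $f$. Thus $Z^+,Z^f$ are the partition functions and $m^+(x),m^f(x)$ are the magnetizations. Put
\[
F=\log\frac{Z^+}{Z^f},\qquad \Gamma(x,y)=\la\sigma_x\sigma_y\ra^+-\la\sigma_x\sigma_y\ra^f .
\]
The derivative of $F$ in the coupling of a lattice edge $xy$ is $\Gamma(x,y)$. Two inequalities of \cite{L77,L74}, which also underlie \eqref{eq:classical}, give
\begin{equation}\label{eq:leb}
\big|m^+(x)m^f(y)-m^+(y)m^f(x)\big|\ \leq\ \Gamma(x,y)\ \leq\ 2m^+(x)m^+(y).
\end{equation}

Both fields can be encoded in one ferromagnet $\cG$. Add two vertices $\gt$ and $\gb$. Join each $x\in\Lambda$ to $\gt$ with coupling $(p_x+f_x)/2$, and to $\gb$ with coupling $(p_x-f_x)/2$. Conditioning on $(\sigma_\gt,\sigma_\gb)=(1,1)$ or $(1,-1)$ gives the two measures. With $s=\la\sigma_\gt\sigma_\gb\ra_\cG$, it follows that
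\begin{equation}\label{eq:ghost}
F=\log\frac{1+s}{1-s},\qquad
\Gamma(x,y)=\frac{2}{1-s^2}\Big(\la\sigma_x\sigma_y\sigma_\gt\sigma_\gb\ra_\cG-s\la\sigma_x\sigma_y\ra_\cG\Big).
\end{equation}
In particular, $F$ is increasing in all couplings of $\cG$.

Let $\operatorname{sg}(x)=1$ if $x_d>0$ and $\operatorname{sg}(x)=-1$ otherwise. Take $\Lambda=[-L,L]^{d-1}\times[-N,N]$ with coupling $\beta$, and let $p$ and $f$ be the fields induced by the boundary conditions $+1$ and $\operatorname{sg}$. Write $F_{L,N}$ for the resulting $F$. The \emph{surface tension} is
\[
\tau(\beta)=\lim_{N\to\infty}\lim_{L\to\infty}\frac{F_{L,N}}{(2L+1)^{d-1}} .
\]
\cite{MMR92} show that the limit exists. They also show that the surface tension $\tau(\beta,\mathbf n)$ in a general unit direction $\mathbf n$ extends to a convex homogeneous function. By lattice symmetry,
\begin{equation}\label{eq:direction}
\|\mathbf n\|_\infty\,\tau(\beta)\leq\tau(\beta,\mathbf n)\leq\|\mathbf n\|_1\,\tau(\beta).
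\end{equation}

\subsection{Backbones}\label{sec:backbone}

We recall the backbone expansion of \cite{A82} and \cite{AF86} in its high-temperature form. Let $\partial\omega$ be the set of vertices of odd degree in an edge set $\omega$, and let $Y_K(A)=\sum_{\partial\omega=A}\prod_{e\in\omega}\tanh J_e$. Then $\la\prod_{x\in A}\sigma_x\ra_K=Y_K(A)/Y_K(\emptyset)$. The \emph{weight} of a family of edge sets is its contribution to this ratio.

Order the edges of $\cG$, with the lattice edges first. Given $\omega$ with $\partial\omega=\{y,u\}$, walk from $y$, always crossing the first unused edge of $\omega$ at the current vertex, and stop on reaching $u$. This walk is the \emph{backbone} of $\omega$ from $y$.

For a walk $\gamma$, let $|\gamma|$ be its number of steps. Let $\bar\gamma$ be the union, over all steps that leave a vertex $v$ by an edge $e$, of the edges at $v$ that come no later than $e$. Call $\gamma$ \emph{admissible} if no step uses an edge of $\bar\gamma'$, where $\gamma'$ is the part of $\gamma$ before that step. For admissible $\gamma$ put
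\begin{equation}\label{eq:rho}
\rho_K(\gamma)=\frac{Y_{K\setminus\bar\gamma}(\emptyset)}{Y_K(\emptyset)}\prod_{e\in\gamma}\tanh J_e
=\frac{\prod_{e\in\gamma}\tanh J_e}{\big\la\prod_{e\in\bar\gamma}(1+\sigma_e\tanh J_e)\big\ra_{K\setminus\bar\gamma}},
\end{equation}
and put $\rho_K(\gamma)=0$ otherwise. The following properties are immediate; the last uses the Griffiths inequalities.

\begin{enumerate}
\item[\textbf{P1}] Let $\gamma$ run from $y$ to $z$ without visiting $u$ before its end. The sets $\omega$ with $\partial\omega=\{y,u\}$ whose backbone from $y$ begins with $\gamma$ have weight $\rho_K(\gamma)\la\sigma_z\sigma_u\ra_{K\setminus\bar\gamma}$.
\item[\textbf{P2}] $\rho_K(\gamma\gamma')=\rho_K(\gamma)\rho_{K\setminus\bar\gamma}(\gamma')$ for a concatenation $\gamma\gamma'$.
\item[\textbf{P3}] The denominator on the right of \eqref{eq:rho} is increasing in all couplings.
\end{enumerate}

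Define the \emph{short backbone kernel}
\[
\kappa_K^T(y,u)=\sum_\gamma\rho_K(\gamma),
\]
where $\gamma$ ranges over the walks from $y$ to $u$ that use only lattice edges, have at most $T$ steps, and visit $u$ only at their end.

\subsection{Why a Mean Field Comparison Gives the Exponent}

Let $\eps=\beta-\beta_c$ and $\ell\approx\eps^{-1/2}$. The derivative of $\tau$ is the sum of $\Gamma$ over the lattice edges, per unit area. The lower bound in \eqref{eq:leb} detects only the change of $m^f$ along an edge. These changes add up to $2m^*$ across the interface, however wide it is. This gives the second inequality in \eqref{eq:classical}.

Now suppose that the interaction were of Curie-Weiss type on blocks of side $\ell$. A typical interacting pair would be at distance about $\ell$, so about $\ell$ times as many pairs would straddle the interface. The same argument would then give a derivative of order $(m^*)^2\ell\approx\eps^{1/2}$, which integrates to $\eps^{3/2}$.

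It remains to trade distant pairs for edges. In the random current representation, $\Gamma(x,u)$ counts configurations in which $x$ and $u$ lie in two disjoint clusters, attached to $\gt$ and $\gb$. We run an auxiliary backbone of length about $\ell^2$ from $u$ to $x$, and stop it when it comes next to the cluster of $x$. The stopped walk can be absorbed into the cluster of $u$, and the two clusters then meet along an edge. Since a walk of this length hardly feels the difference between $\beta$ and $\beta_c$, the price is a bounded number of bubble diagrams.

\section{Abstract Result}\label{sec:abstract}

Let $\Lambda\subset\Z^d$ be finite, with coupling $\beta$ on its lattice edges. Consider the following conditions.

\begin{enumerate}
\item[\textbf{C1}] $\beta_c/2\leq\beta_-<\beta_c\leq\beta\leq\beta_+\leq2\beta_c$. We write $\delta=\beta_+-\beta_-$, $G_-=G_{\beta_-}$ and $\chi=\chi(\beta_-)$.
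\item[\textbf{C2}] The field $p$ is a constant $h$ with $0<h\leq\delta/\chi$, and $|f|\leq h$. We write $G_+(x)=\la\sigma_0\sigma_x\ra_{\beta_+,h}$.
\item[\textbf{C3}] The number $B$ satisfies $\sum_xG_-(x)G_+(x+w)\leq B$ for every $w\in\Z^d$.
\item[\textbf{C4}] The integer $T\geq1$ satisfies $TB\Delta\leq1$, where $\Delta=\delta B(1+\delta\chi)$.
\end{enumerate}

Let $\cH$ be the graph with coupling $\beta_-$ on the lattice edges of $\Lambda$ and no edges at $\gt$ or $\gb$. Two-point functions between sites of $\Lambda$ are at most $G_-$ in $\cH$ and at most $G_+$ in $\cG$. The same is true after lowering any couplings. Note also that $G_-\leq G_+$ and $B\geq1$.

\begin{theorem}\label{thm:abstract}
Under \textbf{C1}--\textbf{C4},
\[
\sum_{u,x\in\Lambda}\kappa_\cH^T(u,x)\,\Gamma(u,x)\ \leq\ C\,TB^3\sum_{x,y\in\Lambda:\ x\sim y}\Gamma(x,y).
\]
\end{theorem}

\begin{remark}
There is no additive error term, and the constant does not depend on $\Lambda$ or $f$. This is what allows us to sum over a region much thicker than the interface without knowing where the interface lies.
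\end{remark}

The resulting bound on the surface tension involves the function
\[
\theta(r)=\Big(\tfrac12G_-(r)-\tfrac dT\,(G_-*G_-)(r)\Big)_+,\qquad r\in\Z^d .
\]
Lemma~\ref{lem:kernel} below shows that $\theta$ bounds the kernel $\kappa^T_\cH$ from below away from the boundary.

\begin{theorem}\label{thm:lower}
Fix $\beta_-,\beta_+,B,T$, and suppose that \textbf{C1}--\textbf{C4} hold for all sufficiently small $h>0$. Then
\[
\tau(\beta_+)\ \geq\ \frac{c}{TB^3}\Big(\sum_{r:\ r_d\geq1}r_d\,\theta(r)\Big)\int_{\beta_c}^{\beta_+}m^*(\beta)^2\,d\beta .
\]
\end{theorem}

The proofs are in Appendices~\ref{app:abstract} and~\ref{app:lower}. To check \textbf{C3} we use \textbf{F1} and Parseval's identity, which give
\begin{equation}\label{eq:bubble}
\sum_xG_-(x)G_+(x+w)\leq m(\beta_+,h)^2\chi+C\int_{[-\pi,\pi]^d}\frac{\min(\chi,|k|^{-2})}{|k|^2}\,dk .
\end{equation}
The integral is at most $C$ for $d\geq5$, and at most $C\log(2+\chi)$ for $d=4$.

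\section{The Surface Tension above Four Dimensions}\label{sec:high}

\begin{theorem}\label{thm:high}
Let $d\geq5$. There are $c,C,\eps_0>0$ such that for every $0<\eps\leq\eps_0$ and every unit vector $\mathbf n$,
\[
c\,\eps^{3/2}\leq\tau(\beta_c+\eps,\mathbf n)\leq C\,\eps^{3/2}.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:direction} it is enough to treat $\tau(\beta_c+\eps)$. The upper bound follows from Theorem~\ref{thm:upper} with $\nu=1/2$, using \textbf{F3} and \textbf{F4}.

For the lower bound take $\beta_\pm=\beta_c\pm\eps$. Then $\delta\chi\leq C$ by \textbf{F2}. For small $h$ we have $m(\beta_+,h)\leq2m^*(\beta_+)$, so \eqref{eq:bubble} and \textbf{F3} show that \textbf{C3} holds with a constant $B$. Hence \textbf{C4} holds with $T=\lfloor1/(B\Delta)\rfloor\asymp\eps^{-1}$.

By \textbf{F1} and $d\geq5$, we have $(G_-*G_-)(r)\leq C|r|^{4-d}$. Let $\ell=\lfloor c_1\eps^{-1/2}\rfloor$, with $c_1$ a small constant. By \textbf{F4}, and by $G_-(r)\geq c$ for $|r|=1$,
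\begin{equation}\label{eq:theta}
\theta(r)\geq|r|^{2-d}\big(c-C\eps|r|^2\big)\geq\tfrac c2|r|^{2-d}\qquad(1\leq|r|\leq\ell).
\end{equation}
Therefore $\sum_{r_d\geq1}r_d\theta(r)\geq c\ell^3$. The integral in Theorem~\ref{thm:lower} is at least $c\eps^2$ by \textbf{F3}. We conclude that $\tau(\beta_+)\geq c\,\eps\cdot\eps^{-3/2}\cdot\eps^2=c\,\eps^{3/2}$.
\end{proof}

The same choice of parameters gives the comparison announced in the introduction. For a cube $Q$ let $m_Q=|Q|^{-1}\sum_{x\in Q}\sigma_x$, so that $|Q|m_Q^2$ is the Curie-Weiss form of $Q$.

\begin{corollary}\label{cor:cw}
Let $d\geq5$, $\beta=\beta_c+\eps$ with $0<\eps\leq\eps_0$, and $\ell=\lfloor c_1\eps^{-1/2}\rfloor$. There are $h_0(\eps)>0$ and $M(\eps)$ with the following property. If $|f|\leq p=h\leq h_0$, and $Q_1,Q_2,\dots$ are disjoint cubes of side $\ell$ at distance more than $M$ from $\Lambda^c$, then
\[
\sum_{x\sim y}\Big(\la\sigma_x\sigma_y\ra^+-\la\sigma_x\sigma_y\ra^f\Big)\ \geq\ c\sum_i|Q_i|\Big(\la m_{Q_i}^2\ra^+-\la m_{Q_i}^2\ra^f\Big).
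\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:kernel} and \eqref{eq:theta}, $\kappa_\cH^T(u,x)\geq c\ell^{2-d}\geq cT/|Q_i|$ for distinct $u,x\in Q_i$. Now apply Theorem~\ref{thm:abstract}, using $\Gamma\geq0$ and $\Gamma(x,x)=0$.
\end{proof}

\section{A Reversed Simon--Lieb Inequality for Short Backbones}\label{sec:reverse}

The inequality of \cite{S80} and \cite{Li80} bounds a correlation from above by a weighted sum of correlations from other points. We need the following standard form of it.

\begin{lemma}\label{lem:simon}
Let $0\leq J'\leq J$ be couplings on a finite graph. Summing over oriented edges,
\[
\la\sigma_x\sigma_y\ra_J\leq\la\sigma_x\sigma_y\ra_{J'}+\sum_{(a,a')}\la\sigma_x\sigma_a\ra_{J'}\,(J-J')_{aa'}\,\la\sigma_{a'}\sigma_y\ra_J .
\]
\end{lemma}

The main estimate of this section goes in the opposite direction. Reversed inequalities of this kind, with error terms controlled by a small parameter, appear in \cite{DP24} and \cite{DMPS26}. Here there is no small parameter, and we pay a factor of the bubble instead, as in \cite{AG83}. Assume \textbf{C1}--\textbf{C4}, and put
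\[
T'=2dB(T+1),\qquad\text{so that}\qquad T'\delta\leq T'\Delta\leq4d .
\]

\begin{lemma}\label{lem:reverse}
Let $S$ be any set of vertices with $\gb\notin S$, and let $\psi_S(u)=\la\sigma_u\sigma_\gb\ra_{\cG\setminus S}$. For every $y\in\Lambda\setminus S$,
\[
\sum_{u\in\Lambda}\kappa^{T'}_{\cG\setminus S}(y,u)\,\psi_S(u)\leq C\,T'B\,\psi_S(y).
\]
\end{lemma}

Two obstacles stand between this lemma and Theorem~\ref{thm:abstract}. The auxiliary backbone runs from $u$ towards $y$, and $\kappa$ is not symmetric. Also, it lives in $\cH$ and not in $\cG$. The next lemma removes both.

\begin{lemma}\label{lem:turn}
For every set $S$ of vertices and all $u,y\in\Lambda\setminus S$,
\[
\kappa^T_{\cH\setminus S}(u,y)\ \leq\ 2\,\kappa^{T'}_{\cH\setminus S}(y,u)\ \leq\ C\,\kappa^{T'}_{\cG\setminus S}(y,u).
\]
\end{lemma}

Finally, short backbones carry a good part of the two-point function.

\begin{lemma}\label{lem:kernel}
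For every $r\in\Z^d$ there is $M=M(r,\beta_-)$ such that $\kappa_\cH^T(u,u+r)\geq\theta(r)$ whenever $u$ is at distance more than $M$ from $\Lambda^c$.
\end{lemma}

The four lemmas are proved in Appendix~\ref{app:lemmas}.

\section{Cutting the Lattice at Small Cost}\label{sec:upper}

The first inequality in \eqref{eq:classical} comes from deleting one layer of edges and bounding the magnetization along it by $m^*$. We delete the layer gradually. First we make a slab of the width of the correlation length slightly subcritical, which halves the magnetization in a thinner slab. Then we weaken the thinner slab twice as much, and so on. The squared magnetization falls faster than the cost per edge grows, so the first step dominates.

\begin{theorem}\label{thm:upper}
Let $d\geq2$ and $\nu>0$. Suppose that $R(\beta_c-\lambda)\leq C_0\lambda^{-\nu}$ for all $0<\lambda\leq\beta_c/2$. Then there is $C=C(d,\nu,C_0)$ such that
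\[
\tau(\beta_c+\eps)\leq C\,m^*(\beta_c+\eps)^2\,\eps^{1-\nu}\qquad(0<\eps\leq\beta_c/2).
\]
\end{theorem}

The proof is in Appendix~\ref{app:upper}.

\section{The Surface Tension in Four Dimensions}\label{sec:four}

In four dimensions the bubble diverges, but slowly. Since it enters Theorem~\ref{thm:lower} only polynomially, the exponent is unchanged.

\begin{theorem}\label{thm:four}
Let $d=4$. As $\eps\downarrow0$, uniformly over unit vectors $\mathbf n$,
\[
\tau(\beta_c+\eps,\mathbf n)=\eps^{3/2+o(1)}.
\]
\end{theorem}

\begin{proof}
Again we use \eqref{eq:direction}. Fix $0<\eta<1/2$. By \textbf{F4}, Theorem~\ref{thm:upper} applies with $\nu=1/2+\eta$. Together with \textbf{F3} it gives $\tau(\beta_c+\eps)\leq\eps^{3/2-\eta+o(1)}$.

For the lower bound take $\beta_\pm=\beta_c\pm\eps$. By \eqref{eq:bubble}, \textbf{F2} and \textbf{F3}, we may take $B=\eps^{o(1)}$ and $T=\lfloor1/(B\Delta)\rfloor=\eps^{-1+o(1)}$. Let $\ell=\eps^{-1/2+\eta}$, which is at most $R(\beta_-)$ for small $\eps$. Since $G_-*G_-\leq B$, we get from \textbf{F4} that
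\[
\theta(r)\geq\frac{c}{\ell^2\log\ell}-\frac{4B}{T}\geq\frac{c}{2\ell^2\log\ell}\qquad(2\leq|r|\leq\ell).
\]
Thus $\sum_{r_d\geq1}r_d\theta(r)\geq c\ell^3/\log\ell$, and Theorem~\ref{thm:lower} gives $\tau(\beta_c+\eps)\geq\eps^{3/2+3\eta+o(1)}$. Let $\eta\downarrow0$.
\end{proof}

\appendix

\section{Proof of the Abstract Theorem~\ref{thm:abstract}}\label{app:abstract}

\paragraph{Random currents.} A current $n$ on $K$ assigns a nonnegative integer to each edge. It has weight $w(n)=\prod_eJ_e^{n_e}/n_e!$, and $\partial n$ is its set of vertices of odd degree. For a subgraph $K'\subset K$ and an event $\mathcal E$ determined by $n+n'$, put
\[
[A,A'](\mathcal E)=\frac{\sum_{\partial n=A,\ \partial n'=A'}w(n)w(n')\mathbf 1_{\mathcal E}}{\sum_{\partial n=\emptyset,\ \partial n'=\emptyset}w(n)w(n')},
\]
where $n$ is a current on $K$ and $n'$ is a current on $K'$. We write $xy$ for the source set $\{x\}\triangle\{y\}$, and similarly for longer lists. The total mass of $[A,A']$ is $\la\prod_A\sigma\ra_K\la\prod_{A'}\sigma\ra_{K'}$. The switching lemma \citep{GHS70,A82,ADS15} states that
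\begin{equation}\label{eq:switch}
[A,\emptyset]\big(\mathcal E,\ x\conn y\text{ in }K'\big)=[A\triangle xy,\ xy](\mathcal E),
\end{equation}
where connections use the edges on which $n+n'$ is positive. In the rest of this appendix $K'=K$, and $K=\cG$ unless stated otherwise.

\paragraph{Two disjoint clusters.} For $x,y\in\Lambda$ define
\[
\Psi(x,y)=[xy\gt\gb,\emptyset](\gt\nconn\gb,\ x\conn\gt).
\]
By \eqref{eq:switch}, the bracket in \eqref{eq:ghost} equals $[xy\gt\gb,\emptyset](\gt\nconn\gb)$. Each cluster contains an even number of sources. So on this event one of $x,y$ is connected to $\gt$ and the other to $\gb$, and
\begin{equation}\label{eq:gammapsi}
\Gamma(x,y)=\frac{2}{1-s^2}\big(\Psi(x,y)+\Psi(y,x)\big).
\end{equation}

Let $W_x(S)=[x\gt,\emptyset](\text{the cluster of $\gt$ is }S)$, which vanishes unless $x\in S$. Let $W'_y(D)=[y\gb,\emptyset](\text{the cluster of $\gb$ is }D)$. Given a cluster, the currents outside it are independent currents on the graph with that cluster removed. Summing over the cluster of $\gt$, or over that of $\gb$, therefore gives
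\begin{equation}\label{eq:twoforms}
\Psi(x,y)=\sum_{S\not\ni\gb}W_x(S)\,\psi_S(y)=\sum_{D\not\ni\gt}W'_y(D)\,\la\sigma_x\sigma_\gt\ra_{\cG\setminus D}.
\end{equation}

We claim that for $x,a,y\in\Lambda$,
\begin{equation}\label{eq:shift}
\sum_{S\not\ni\gb,\ S\ni a}W_x(S)\,\psi_S(y)\leq G_+(x-a)\,\Psi(a,y).
\end{equation}
The left side is $[xy\gt\gb,\emptyset](\gt\nconn\gb,\ x\conn\gt,\ a\conn\gt)$. Sum over the cluster $D$ of $\gb$, and apply \eqref{eq:switch} in $\cG\setminus D$ to the connection $a\conn\gt$. The result is
\[
\sum_{D\not\ni\gt}W'_y(D)\,\la\sigma_x\sigma_a\ra_{\cG\setminus D}\,\la\sigma_a\sigma_\gt\ra_{\cG\setminus D}.
\]
The middle factor is at most $G_+(x-a)$, so \eqref{eq:shift} follows from \eqref{eq:twoforms}.

\paragraph{The auxiliary backbone.} Fix $x\in\Lambda$ and a set $S$ with $x\in S$ and $\gb\notin S$. Let $\partial S$ be the set of sites in $\Lambda\setminus S$ with a lattice neighbor in $S$. A backbone in $\cH$ from $u\notin S$ to $x$ visits $\partial S$ before it visits $S$. Cut it at its first visit to $\partial S$, at a site $y$ say, and call the initial part $\gamma$.

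The walk $\gamma$ avoids $S$ and visits $y$ only at its end. By \textbf{P3}, $\rho_\cH(\gamma)\leq\rho_{\cH\setminus S}(\gamma)$. By \textbf{P1}, the continuations of $\gamma$ contribute a factor of at most $G_-(x-y)$. Hence
\[
\kappa^T_\cH(u,x)\leq\sum_{y\in\partial S}\kappa^T_{\cH\setminus S}(u,y)\,G_-(x-y).
\]
Multiply by $\psi_S(u)$, which vanishes for $u\in S$, and sum over $u$. Lemmas~\ref{lem:turn} and~\ref{lem:reverse}, with $T'\leq4dBT$, give
\[
\sum_u\kappa^T_\cH(u,x)\,\psi_S(u)\leq C\,TB^2\sum_{y\in\partial S}G_-(x-y)\,\psi_S(y).
\]
Now multiply by $W_x(S)$ and sum over $S$. Since $\mathbf 1_{y\in\partial S}\leq\sum_{a\sim y}\mathbf 1_{a\in S}$, equations \eqref{eq:twoforms} and \eqref{eq:shift} give
\[
\sum_u\kappa^T_\cH(u,x)\,\Psi(x,u)\leq C\,TB^2\sum_{(a,y):\ a\sim y}G_-(x-y)\,G_+(x-a)\,\Psi(a,y).
\]
Summing over $x$ and using \textbf{C3}, we obtain
\[
\sum_{u,x}\kappa^T_\cH(u,x)\,\Psi(x,u)\leq C\,TB^3\sum_{(a,y):\ a\sim y}\Psi(a,y).
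\]
Exchanging $\gt$ and $\gb$ replaces $f$ by $-f$ and transposes $\Psi$. So the same bound holds with $\Psi(u,x)$ on the left. Add the two bounds and use \eqref{eq:gammapsi}. \qed

\section{Proofs of the Backbone Estimates}\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:simon}]
Split each edge into two parallel edges with couplings $J'$ and $J-J'$, and let $K'$ consist of those of the first kind. By \eqref{eq:switch},
\[
\la\sigma_x\sigma_y\ra_J-\la\sigma_x\sigma_y\ra_{J'}=[xy,\emptyset](x\nconn y\text{ in }K').
\]
On this event the $K'$-cluster of $x$ contains exactly one source of $n$. So some edge $aa'$ of the second kind, with $a$ in that cluster, has $n_{aa'}$ odd. Lowering $n_{aa'}$ by one costs a factor of at most $(J-J')_{aa'}$. The resulting configurations have total mass at most $[xyaa',\emptyset](x\conn a\text{ in }K')$. By \eqref{eq:switch} this equals $\la\sigma_{a'}\sigma_y\ra_J\la\sigma_x\sigma_a\ra_{J'}$.
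\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reverse}]
Write $K=\cG\setminus S$ and $\psi=\psi_S$. Fix a walk $\gamma=(\gamma_0,\gamma_1,\dots)$ that contributes to $\kappa_K^{T'}(y,u)$. Let $V$ be its vertex set and $\gamma^{k}$ its first $k$ steps. Apply Lemma~\ref{lem:simon} from $\gb$ to $u$, with the couplings of $K\setminus V$ as $J'$. Since $u\in V$ and $\gb\notin V$,
\[
\psi(u)\leq\sum_{z\in V,\ z'\notin V}\la\sigma_\gb\sigma_{z'}\ra_{K\setminus V}\,J_{z'z}\,G_+(u-z).
\]
Suppose that $\gamma$ first visits $z$ at time $k$. Every edge of $\bar\gamma^k$ meets $\{\gamma_0,\dots,\gamma_{k-1}\}$. So $K\setminus\bar\gamma^k$ contains both $K\setminus V$ and the edge $zz'$, and the Griffiths inequalities give
\[
\la\sigma_z\sigma_\gb\ra_{K\setminus\bar\gamma^k}\geq\tanh(J_{zz'})\,\la\sigma_{z'}\sigma_\gb\ra_{K\setminus V}.
\]
The couplings are bounded by $2\beta_c$, and $z$ has at most $2d+2$ neighbors. Hence
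\[
\psi(u)\leq C\sum_{k=0}^{|\gamma|}G_+(u-\gamma_k)\,\la\sigma_{\gamma_k}\sigma_\gb\ra_{K\setminus\bar\gamma^k}.
\]
Multiply by $\rho_K(\gamma)$, sum over $\gamma$ and $u$, and split $\gamma$ at time $k$ using \textbf{P2}. This gives
\begin{equation}\label{eq:split}
\sum_u\kappa_K^{T'}(y,u)\psi(u)\leq C\sum_{k\leq T'}\ \sum_{|\alpha|=k}\rho_K(\alpha)\la\sigma_{z}\sigma_\gb\ra_{K\setminus\bar\alpha}\sum_uG_+(u-z)\,\kappa^{T'}_{K\setminus\bar\alpha}(z,u),
\end{equation}
where $\alpha$ ranges over lattice walks from $y$, and $z$ denotes its endpoint.

To bound the last sum, lower the lattice couplings of $K\setminus\bar\alpha$ to $\beta_-$ and delete the edges at $\gt$ and $\gb$. By \textbf{P3} and \textbf{P1},
\[
\kappa^{T'}_{K\setminus\bar\alpha}(z,u)\leq\Big(\frac{\tanh\beta}{\tanh\beta_-}\Big)^{T'}G_-(u-z)\leq e^{C\delta T'}G_-(u-z)\leq C\,G_-(u-z).
\]
So the sum over $u$ in \eqref{eq:split} is at most $CB$.

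By \textbf{P1}, $\rho_K(\alpha)\la\sigma_z\sigma_\gb\ra_{K\setminus\bar\alpha}$ is the weight of the sets $\omega$ with $\partial\omega=\{y,\gb\}$ whose backbone from $y$ begins with $\alpha$. For fixed $k$ these families are disjoint, so their weights add up to at most $\psi(y)$. There are at most $T'+1$ values of $k$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:turn}]
\emph{Reversing the direction.} Let $K=\cH\setminus S$. Consider the sets $\omega$ with $\partial\omega=\{u,y\}$ whose backbone from $u$ is a given walk $\gamma$ with $|\gamma|\leq T$. Normalize their weights to a probability measure. Then $\omega\setminus\gamma$ is an even subgraph of $K\setminus\bar\gamma$, with probability proportional to $\prod\tanh J_e$. This is the law of the set of odd edges of a sourceless current. By \eqref{eq:switch}, the probability that it connects $z$ to $v$ is at most
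\[
[\emptyset,\emptyset](z\conn v)=\la\sigma_z\sigma_v\ra^2_{K\setminus\bar\gamma}\leq G_-(v-z)^2 .
\]
Sum over the vertices $z$ of $\gamma$ and over all $v$. The component of $\omega$ that contains $\gamma$ thus has at most $(T+1)B$ vertices in expectation. With probability at least $1/2$ it has at most $2(T+1)B$ vertices, and hence at most $T'$ edges. The backbone from $y$ lies in this component and repeats no edge, so it then has at most $T'$ steps. Summing over $\gamma$ proves the first inequality.

\emph{Comparing energies.} Let $J'\leq J$ be couplings dominated by those of $\cH$ and $\cG$ respectively, with $J-J'\leq\delta$ on lattice edges. We claim that for $x,x'\in\Lambda$,
\begin{equation}\label{eq:energy}
\la\sigma_x\sigma_{x'}\ra_J-\la\sigma_x\sigma_{x'}\ra_{J'}\leq C\Delta .
\end{equation}
Let $P$ and $P'$ be the matrices of two-point functions for $J$ and $J'$, and let $U=J-J'$. Applying Lemma~\ref{lem:simon} once from each end gives, entrywise,
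\[
P-P'\leq P'UP'+P'UPUP' .
\]
The matrix $P'$ vanishes between $\Lambda$ and $\{\gt,\gb\}$. So the $(x,x')$ entry of the first term is at most $2d\delta B$. In the second term, the summands in which both factors $U$ are lattice edges add up to at most $(2d\delta)^2\chi B$. The others add up to at most $2h\chi(2d\delta\chi+h\chi)$, which is at most $C\delta^2\chi$ by \textbf{C2}. This proves \eqref{eq:energy}.

\emph{Changing the graph.} Let $\gamma$ be an admissible lattice walk that avoids $S$. The lattice edges come first in our order, so $\bar\gamma$ consists of at most $2d|\gamma|$ lattice edges. For $K=\cG\setminus S$ or $K=\cH\setminus S$, let $K_t$ be $K$ with the couplings on $\bar\gamma$ multiplied by $t$. Then
\[
\rho_K(\gamma)=\prod_{e\in\gamma}\tanh J_e\ \prod_{e\in\bar\gamma}\cosh J_e\ \exp\Big(-\sum_{e\in\bar\gamma}J_e\int_0^1\la\sigma_e\ra_{K_t}\,dt\Big).
\]
The two products are larger for $\cG\setminus S$ than for $\cH\setminus S$. By \eqref{eq:energy} and $\delta\leq\Delta$, the two exponents differ by at most $C\Delta|\gamma|$. Thus $\rho_{\cH\setminus S}(\gamma)\leq e^{C\Delta|\gamma|}\rho_{\cG\setminus S}(\gamma)$. Since $T'\Delta\leq4d$, the second inequality follows.
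\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Let $x=u+r$. Cutting at the first visit to $z$ and using \textbf{P1}, the backbones from $u$ to $x$ that visit $z$ have weight at most $G_-(z-u)G_-(x-z)$. A backbone with more than $T$ steps visits more than $T/d$ sites. So such backbones have total weight at most $d(G_-*G_-)(r)/T$, and
\[
\kappa_\cH^T(u,x)\geq\la\sigma_u\sigma_x\ra_\cH-\tfrac dT(G_-*G_-)(r).
\]
The first term tends to $G_-(r)$ as the distance from $u$ to $\Lambda^c$ tends to infinity.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Take $\Lambda=[-L,L]^d$, $p=h$ and $f=h\operatorname{sg}$, with $h$ small. Write $F_L(\beta)$ for the corresponding $F$, and $A_L=(2L+1)^{d-1}$. Fix a finite set $\mathcal R\subset\{r:r_d\geq1\}$, and put $\Theta=\sum_{r\in\mathcal R}r_d\theta(r)$.

\paragraph{Distant pairs across the interface.} Fix $\beta\in[\beta_c,\beta_+]$, and let $m=m(\beta,h)$, so that $m>0$ and $m\geq m^*(\beta)$. The Gibbs states for the fields $h$ and $-h$ are unique. We can therefore choose $M$, independent of $L$, such that every $x$ at distance more than $M$ from $\Lambda^c$ satisfies
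\[
m/2\leq m^+(x)\leq m,\qquad\text{and}\qquad\operatorname{sg}(x)\,m^f(x)\geq m/2\ \text{ if }|x_d|>M .
\]
Call such sites \emph{deep}. Increase $M$ so that Lemma~\ref{lem:kernel} also applies at deep sites for all $r\in\mathcal R$.

Let $q=m^f/m^+$. For deep $x$ and $y$, \eqref{eq:leb} gives
\[
\Gamma(x,y)\geq\tfrac14m^2\,|q(x)-q(y)| .
\]
Moreover, $q\geq1/2$ at deep sites above height $M$, and $q\leq-1/2$ at deep sites below height $-M$.

Fix $r\in\mathcal R$. From each $u$ with $-M-r_d\leq u_d<-M$, follow the progression $u,u+r,u+2r,\dots$ until its height exceeds $M$. These $r_dA_L$ progressions are disjoint, and all but $O(L^{d-2})$ of them consist of deep sites. Along each of those, $q$ increases by at least $1$. Hence
\[
\sum_{u,x}\kappa^T_\cH(u,x)\Gamma(u,x)\geq\tfrac14m^*(\beta)^2\,\Theta\,A_L\,(1-o(1))\qquad(L\to\infty).
\]
The derivative $F_L'(\beta)$ is the sum of $\Gamma$ over the lattice edges. So Theorem~\ref{thm:abstract} gives
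\[
\liminf_{L\to\infty}\frac{F_L'(\beta)}{A_L}\geq\frac{c\,\Theta}{TB^3}\,m^*(\beta)^2 .
\]
Since $F_L\geq0$ and $F_L'\geq0$, Fatou's lemma yields
\begin{equation}\label{eq:fatou}
\liminf_{L\to\infty}\frac{F_L(\beta_+)}{A_L}\geq\frac{c\,\Theta}{TB^3}\int_{\beta_c}^{\beta_+}m^*(\beta)^2\,d\beta .
\end{equation}

\paragraph{Removing the field.} Fix $N<L$. Deleting both fields from the slab $|x_d|\leq N$ changes $F_L$ by at most $2h(2N+1)A_L$. Next, raise the remaining couplings to $\gt$ and $\gb$ to infinity, and add the couplings to the lateral boundary. By \eqref{eq:ghost} this can only increase $F$, and it produces the graph that defines $F_{L,N}$. Therefore, at $\beta_+$,
\[
F_L\leq F_{L,N}+2h(2N+1)A_L .
\]
The right side of \eqref{eq:fatou} does not depend on $h$. Let $L\to\infty$, then $h\downarrow0$, then $N\to\infty$. Finally let $\mathcal R$ increase to $\{r:r_d\geq1\}$. \qed

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

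Here the constants may depend on $\nu$ and $C_0$. Write $m^*=m^*(\beta_c+\eps)$. Let $n$ be the largest integer with $2^n\eps\leq\beta_c/2$. Put $\lambda_k=2^k\eps$ for $0\leq k\leq n$, and $\lambda_{n+1}=\beta_c\leq4\lambda_n$. Define widths by
\[
w_{n+1}=1,\qquad w_k=w_{k+1}+2R(\beta_c-\lambda_k)+1\quad(0\leq k\leq n).
\]
Summing a geometric series shows that $w_k\leq C\lambda_k^{-\nu}$. Let $\Sigma_k=\{x:|x_d|\leq w_k\}$.

Start with all couplings equal to $\beta_c+\eps$. At stage $k=0,\dots,n+1$, lower to $\beta_c-\lambda_k$ the couplings of all edges with both endpoints in $\Sigma_k$. Each coupling changes by at most $2\lambda_k$ at stage $k$. Let $m_k(x)$ be the magnetization of the infinite-volume plus state just before stage $k$, and let $M_k=\sup_{x\in\Sigma_k}m_k(x)$. Thus $M_0=m^*$.

\paragraph{The magnetization halves at each stage.} Let $k\leq n$ and $x\in\Sigma_{k+1}$. Choose $S$ as in \eqref{eq:sharp} for the coupling $\beta_c-\lambda_k$, with diameter at most $2R(\beta_c-\lambda_k)$. The set $x+S$ and its neighbors lie in $\Sigma_k$. So after stage $k$ every edge that meets $x+S$ has coupling $\beta_c-\lambda_k$.

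Apply Lemma~\ref{lem:simon} in a large box, from $x$ to the plus boundary viewed as a single vertex, with $J'$ supported on the edges inside $x+S$. In the infinite-volume limit this gives
\[
m_{k+1}(x)\leq\tfrac12\sup_{\Sigma_k}m_{k+1}\leq\tfrac12M_k .
\]
Hence $M_k\leq2^{-k}m^*$ for all $k\leq n+1$.

\paragraph{The cost of each stage.} Carry out the same stages in the system that defines $F_{L,N}$, with $N>w_0$, lowering the couplings continuously. After the last stage no edge joins height $0$ to height $1$. Then $\gt$ and $\gb$ are disconnected, and $F=0$ by \eqref{eq:ghost}. So $F_{L,N}$ is the sum of the decreases of $F$ over all stages.

By \eqref{eq:leb}, the derivative of $F$ in the coupling of an edge $xy$ is at most $2m^+(x)m^+(y)$. During stage $k$, the magnetization $m^+$ is at most its value just before that stage. Consider the sites of $\Sigma_k$ at distance more than $N$ from the lateral boundary. By monotonicity in the volume, this value is at most $M_k+o(1)$ at all of them, where $o(1)\to0$ as $N\to\infty$, uniformly in $L$. For fixed $N$, the other edges of $\Sigma_k$, including those to the lateral boundary, number $O(L^{d-2})$, and each has derivative at most $2$.

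Divide by $(2L+1)^{d-1}$, and let $L\to\infty$ and then $N\to\infty$. We obtain
\[
\tau(\beta_c+\eps)\leq C\sum_{k=0}^{n+1}\lambda_kw_kM_k^2\leq C\,(m^*)^2\,\eps^{1-\nu}\sum_{k\geq0}2^{k(1-\nu)}4^{-k}\leq C\,(m^*)^2\,\eps^{1-\nu}.
\]
This completes the proof. \qed

\end{document}
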